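# Evolutionary, symmetric $p$-Laplacian in three dimensions. Hölder continuity of gradients and regularity of the Smagorinsky model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the evolutionary symmetric $p$-Laplacian in three space dimensions for $2\le p\le3$, the degenerate case included. We prove that the gradient of every local weak solution is Hölder continuous. This is the DiBenedetto–Friedman theorem for a system without the Uhlenbeck structure. The method also admits pressure and convection. For non-degenerate power-law fluids with $11/5\le p\le3$, every weak solution has a Hölder continuous gradient at positive times, both on the torus and inside a domain with no-slip walls. In particular, the periodic Smagorinsky model has global classical solutions for arbitrarily large data. The proof combines a weighted monotonicity formula for the time derivative with a coercivity inequality for a nonlocal bilinear form, which is proved in the Appendix.

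## 1. Introduction

Write $Du=\frac12(\nabla u+\nabla^Tu)$. This paper concerns the system
$$u_t-\operatorname{div}\mathcal A(Du)=0\tag{1}$$
in three space dimensions, and its hydrodynamic counterpart
$$u_t+\operatorname{div}(u\otimes u)-\operatorname{div}\mathcal A(Du)+\nabla\pi=f,\qquad \operatorname{div}u=0.\tag{2}$$
The model tensors $\mathcal A(Q)$ are
$$(\mu+|Q|)^{p-2}Q,\qquad(\mu^2+|Q|^2)^{\frac{p-2}2}Q,\qquad(\nu_0+\nu_1|Q|^{p-2})Q.$$
With the last of them and $p=3$, system (2) is the Smagorinsky model [17].

We show that for $2\le p\le3$ solutions of (1) have no interior singular points. The same holds for (2) in the non-degenerate case with $11/5\le p\le3$. No maximum principle for $|Du|$ is available. Instead we use two identities that are bilinear in the stress and the strain, one in time and one in space, and we show that both remain coercive under the nonlinear constitutive law.

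## 2. Motivation and known results

For the full-gradient $p$-Laplacian, Hölder continuity of gradients is due to Uhlenbeck [20] in the stationary case and to DiBenedetto & Friedman [7] in the evolutionary one. Both proofs use that a function of $|\nabla u|$ is a subsolution of a scalar equation. This computation breaks down for $Du$.

Burczak & Kaplický [6] single out the analogous result for (1) as the goal of the theory. In three dimensions, for non-degenerate $\mathcal A$, they obtain locally $u_t\in L^\infty(L^2)$ and $u\in L^\infty(W^{2,2})$ when $p<3$, and fractional estimates for larger $p$. These bounds do not control $\sup|\nabla u|$.

System (2) goes back to Ladyzhenskaya [12]. For $p\ge11/5$, periodic strong solutions are constructed in Málek, Nečas, Rokyta & Růžička [13]. Time regularity with no-slip walls is due to Bulíček, Kaplický & Pražák [4]. Hölder continuity of gradients is known in the plane, see Kaplický, Málek & Stará [10], Kaplický [9] and, for the degenerate stationary system, Diening, Kaplický & Schwarzacher [8].

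In three dimensions the literature provides partial regularity, see Seregin [15] for (2) and Burczak [5] for (1), and regular solutions for short times, see Bothe & Prüss [3]. Boundedness of $\nabla u$ for large data is recorded as an open problem in [21, Section 4.1].

## 3. Plan of the paper

Section 4 contains the assumptions and Section 5 the results, which are proved in Section 6. The bilinear form needed for the estimates in space is treated separately in Section 7, the Appendix, which uses only Section 4.

## 4. Preliminaries

### 4.1. Notation

We write $(W)_B$ for the mean of $W$ over $B$, and
$$\operatorname{osc}(W;B)=\big(|W-(W)_B|^2\big)_B^{1/2},\qquad Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0].$$
The symbol $\|\cdot\|_k$ denotes an $L^k$ norm in space. The Bogovskii right inverse of the divergence is $\mathcal B$.

We denote Nikolskii–Bochner spaces in time by $N^{\theta,k}(X)$. For a Gelfand triple $X\subset H\subset X^*$ one has [4, Lemma 3.1]
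$$N^{\theta,p}(X)\cap N^{\theta',p'}(X^*)\subset N^{\frac{\theta+\theta'}2,2}(H).\tag{3}$$

We use the usual *absorption lemma*: if a bounded $I\ge0$ satisfies $I(\rho)\le\frac12I(\rho')+A(\rho'-\rho)^{-k}$ for $r\le\rho<\rho'\le2r$, then $I(r)\le C_kAr^{-k}$.

### 4.2. Structure of nonlinearity

**Assumption 1.** $\mathcal A(Q)=a(|Q|)Q$, where $a\in C^2((0,\infty))$ and, for some $p\in[2,3]$ and $\mu\in[0,1]$,
$$0\le sa'(s)\le a(s),\qquad s^2|a''(s)|\le K_1a(s),\tag{4}$$
$$K_2^{-1}(\mu+s)^{p-2}\le a(s)\le K_2(\mu+s)^{p-2}.\tag{5}$$

All model tensors qualify. Condition (4) is invariant under $a\mapsto a(\lambda\,\cdot)/a(\lambda)$. Throughout we put
$$E=Du,\qquad S=\mathcal A(E),\qquad g=\sqrt{a(|E|)},\qquad V=gE,\qquad h=|V|.$$

Call $\mathfrak g:(0,\infty)\to(0,\infty)$ a *profile* if $\mathfrak g(h)$ is non-decreasing and $h^{-1/3}\mathfrak g(h)$ is non-increasing. Under Assumption 1 there is a profile such that
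$$g=\mathfrak g(h),\qquad S=gV,\qquad E=V/g.\tag{6}$$
At $V=0$ we set $S=E=0$ and $g=\mathfrak g(0+)$. Indeed, $h\mathfrak g'/\mathfrak g=e/(2+e)$ with $e=sa'/a\in[0,1]$. By (4), this quantity is also Lipschitz in $\log h$, with a constant depending only on $K_1$.

**Lemma 1.** *Let $(V,S,E)$ and $(V',S',E')$ satisfy (6) with the same profile. Then*
$$(S-S'):(E-E')\ge|V-V'|^2-\tfrac19(h-h')^2\ge\tfrac89|V-V'|^2,\tag{7}$$
$$|S-S'|\le\tfrac43\max(g,g')\,|V-V'|,\tag{8}$$
$$\max(g,g')\,|E-E'|\le\tfrac{31}{27}|V-V'|.\tag{9}$$

*Proof.* By continuity assume $h,h'>0$. The left side of (7) equals $h^2+h'^2-2\cosh(\log\frac g{g'})\,V:V'$. With $L=\log(h/h')$ we have
$$2hh'\big(\cosh(\log\tfrac g{g'})-1\big)\le2hh'\big(\cosh\tfrac L3-1\big)\le\tfrac29hh'(\cosh L-1)=\tfrac19(h-h')^2.$$
This gives (7). Inequality (8) follows by integration along the segment from $V$ to $V'$.

For (9), by symmetry and scaling it suffices to bound $|E-E'|$ when $h=g=1$. Then $\varrho=|E'|$ lies between $h'$ and $h'^{2/3}$. Hence
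$$|1-\varrho|\le|1-h'|,\qquad 1+\varrho\le1+h'+\tfrac4{27}.$$
This is the claim for parallel and antiparallel $V,V'$. Both $|E-E'|^2$ and $|V-V'|^2$ are affine in the cosine of the angle between $V$ and $V'$, so the general case follows. ∎

We also use (7)–(9) for derivatives in place of differences. On $\{V=0\}$ the derivatives of $V$ and $S$ vanish a.e., and there we read $\nabla S:\nabla E$ as zero.

With a standard mollifier $\varrho_n$ on $\mathbb R$, put
$$a_n(s)=\int\varrho_n(t)\,a\big(e^t\sqrt{s^2+n^{-2}}\big)\,dt.\tag{10}$$
The resulting tensors $\mathcal A_n$ are smooth and converge to $\mathcal A$ locally uniformly. They satisfy Assumption 1 with $\mu_n=\max(\mu,1/n)$ and constants independent of $n$.

### 4.3. Weak solutions

A *local weak solution* of (1) on $\Omega_I=\Omega\times I$, where $\Omega\subset\mathbb R^3$, is a distributional solution in $C(I;L^2)\cap L^p(I;W^{1,p})$.

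For (2), $\Omega$ is either the torus $\mathbb T^3$ or a bounded Lipschitz domain. In the first case $u$ and $f$ have zero spatial mean. In the second, $u=0$ on $\partial\Omega$. The force $f$ is smooth on $\overline\Omega\times[0,\infty)$. A *weak solution* is solenoidal, lies in $L^\infty(0,T;L^2)\cap L^p(0,T;W^{1,p})$ for every $T$, and satisfies (2) against solenoidal test functions. For $p\ge11/5$ one exists for every solenoidal $L^2$ datum, and it is an admissible test function [4, 13].

On time levels we meet the system
$$-\operatorname{div}\mathcal A(Du)+\nabla\pi=\operatorname{div}F,\qquad\text{with either }\pi=0\text{ or }\operatorname{div}u=0.\tag{11}$$

A pair $(S,E)$ of symmetric tensor fields on $\mathbb R^3$ is called *balanced* if $\operatorname{curl}(\operatorname{curl}E)^T=0$ and one of the following holds:

- $\operatorname{div}S=0$;
- $\operatorname{curl}\operatorname{div}S=0$ and $\operatorname{tr}E=0$.

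By Saint-Venant's theorem, the first requirement means that $E=Du$ for some $u$. At a frequency $\xi\ne0$ it says that $\hat E=\xi\otimes e+e\otimes\xi$ for some vector $e$. The two alternatives say that $\hat S\xi=0$, or that $\hat S\xi\parallel\xi$ and $e\cdot\xi=0$. In both cases
$$\hat S(\xi):\overline{\hat E(\xi)}=0.\tag{12}$$

## 5. Results

### 5.1. The results for the model systems

**Corollary 1.** *In three space dimensions the following holds.*

1. *For $2\le p\le3$, every local weak solution of $u_t=\operatorname{div}(|Du|^{p-2}Du)$ has a locally Hölder continuous gradient.*
2. *Let $\mathcal A(Q)=(\nu_0+\nu_1|Q|)Q$ with $\nu_0,\nu_1>0$. Every periodic weak solution of (2) is classical for all $t>0$.*
3. *Let $\mathcal A(Q)=(1+|Q|^2)^{(p-2)/2}Q$ with $11/5\le p\le3$. For smooth initial data, the periodic weak solution of (2) belongs to $C^\infty(\mathbb T^3\times[0,\infty))$.*

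### 5.2. Full main results

**Theorem 1.** *Let Assumption 1 hold, with $\mu=0$ allowed, and let $u$ be a local weak solution of (1) on $\Omega_I$. Then $\nabla u$ is locally Hölder continuous in $\Omega_I$, with an absolute exponent. For every $Q_R\Subset\Omega_I$,*
$$\sup_{Q_{R/2}}|Du|\le C(K_1,K_2)\Big(1+\big(|Du|^p\big)_{Q_R}\Big)^{1/2}.\tag{13}$$

**Theorem 2.** *Let Assumption 1 hold with $\mu>0$ and $11/5\le p\le3$. Let $u$ be any weak solution of (2), periodic or with no-slip walls. Then $\nabla u$ is locally Hölder continuous in $\Omega\times(0,\infty)$.*

*In the periodic case, if $\mathcal A'$ is locally Hölder continuous, then so are $u_t$, $\nabla^2u$ and $\nabla\pi$ for $t>0$. If $\mathcal A$ is smooth, then $u$ is smooth for $t>0$, and up to $t=0$ when $u(0)$ is smooth.*

On time levels we use the following auxiliary estimate. The absolute constant $\gamma_0$ comes from Lemma 4.

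**Theorem 3.** *Let Assumption 1 hold with $a(1)=1$. Let $0<\alpha<1$ and $\gamma=\min(\gamma_0,\alpha/2)$. If $u\in W^{1,p}(B_2)$ solves (11) and $\|V\|_{L^2(B_2)}+[F]_{C^\alpha(B_2)}\le N$, then*
$$\|V\|_{C^\gamma(B_1)}\le C(K_1,\alpha,N).$$

We make no claim for $p>3$, for higher dimensions, or about regularity up to a no-slip wall.

### 5.3. Comparison with the available techniques

Estimating $u_t$ first and then working on time levels is the strategy of Nečas & Šverák [14], followed also in [6, 10]. In the plane any small gain over $u_t\in L^\infty(L^2)$ suffices. In three dimensions one needs $u_t\in L^\infty(L^q)$ with $q>3$, together with a correspondingly large gain in the stationary problem.

Power weights are a classical tool for uniformly elliptic systems with a restricted ellipticity ratio, see Koshelev [11]. Here the ratio between viscosities at different points is unbounded, so those results do not apply. We also use Simon's blow-up approach to Schauder estimates [16] and the intrinsic scaling of [7].

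## 6. Proofs

### 6.1. A weighted estimate for the time derivative

In this subsection $\mu>0$, and $u$ solves
$$u_t-\operatorname{div}\mathcal A(Du)+\nabla\pi=\operatorname{div}F\quad\text{in }\Omega\times(t_1,t_2)$$
in one of two settings.

- **(L)** $\Omega$ is a ball, $\pi=0$, $F=0$, and $\eta=\zeta^2$ with $\zeta\in C_c^\infty(\Omega)$.
- **(G)** $u$ is solenoidal with the boundary conditions of Subsection 4.3, and $\eta\equiv1$.

Put $w=u_t$. We assume
$$\begin{gathered}u\in L^\infty(W^{1,p}),\qquad w\in L^\infty(L^2)\cap L^2(W^{1,2}),\qquad V_t\in L^2(L^2),\\ \|F_t\|_2\le C\big(1+\|w\|_{W^{1,2}}^{1/2}\big).\end{gathered}\tag{14}$$

Fix $t_0\in(t_1,t_2)$ and set $s=t_0-t$ and $b=5/18$. Testing the equation for $w$ with $s^{-2b}w$ would produce the uncontrolled term $s^{-2b-1}|w|^2$. To cancel it, we subtract an average over the past:
$$\mathcal M\phi(t)=b\,s^b\int_{t_1}^t(t_0-t')^{-b-1}\phi(t')\,dt',\qquad v=\mathcal Mw,\qquad y=w-v.$$
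Then
$$v(t_1)=0,\qquad v_t=\frac bs\,y,\qquad\|v(t)\|_2\le\|w\|_{L^\infty(L^2)}.\tag{15}$$
If $t_0$ is a Lebesgue point of $w$, then $v(t)\to w(t_0)$ in $L^2$ as $t\uparrow t_0$.

**Lemma 2.** *Let $J(t_*)=\int_{t_1}^{t_*}s^{-2b}\|\eta V_t\|_2^2\,dt$. For a.e. $t_*\in(t_1,t_0)$ and an absolute $C$,*
$$\begin{aligned}\frac{\|\eta y(t_*)\|_2^2}{(t_0-t_*)^{2b}}+J(t_*)\le{}&C\frac{\|\eta w\|^2_{L^\infty(L^2)}}{(t_0-t_1)^{2b}}\\&+C\int_{t_1}^{t_*}s^{-2b}\int_\Omega\big(g^2|\nabla\eta|^2|y|^2+|F_t||\nabla y|\big),\end{aligned}\tag{16}$$
$$\int_{t_1}^{t_*}s^{-2b}\big(\|\eta g\,Dw\|_2^2+\|\eta g\,Dy\|_2^2\big)\,dt\le CJ(t_*).\tag{17}$$

*Proof.* **Step 1. (Bounds for $v$.)** The function $k(t')=(t_0-t')^{-b-1}$ is increasing, and
$$Dv(t)=b\,s^b\Big(k(t_1)\big(E(t)-E(t_1)\big)+\int_{t_1}^tk'(t')\big(E(t)-E(t')\big)\,dt'\Big).\tag{18}$$
In particular $v\in L^\infty(t_1,t_*;W^{1,p})$. By (9), for a.e. $x$ we have $g(t)|E(t)-E(t')|\le\frac{31}{27}\int_{t'}^t|V_t|$. Inserting this in (18) gives
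$$g\,|Dv|\le\tfrac{31}{27}\,\mathcal M|V_t|.\tag{19}$$

In the variable $s$, with $\phi$ extended by zero, $\mathcal M\phi(s)=b\int_1^\infty\lambda^{-b-1}\phi(\lambda s)\,d\lambda$. By Minkowski's inequality, the norm of $\mathcal M$ on $L^2((t_1,t_*),s^{-2b}dt)$ is at most $b\int_1^\infty\lambda^{-3/2}d\lambda=\frac59$. Together with (9) and (19), this proves (17). With (8) it also gives
$$\int_{t_1}^{t_*}s^{-2b}\int_\Omega\eta^2|S_t:Dv|\le\frac43\cdot\frac{31}{27}\cdot\frac59\,J=\frac{620}{729}\,J.\tag{20}$$

**Step 2. (The energy inequality.)** Let $\partial^\delta$ be the forward difference quotient in time, and $y_\delta=\partial^\delta u-v$. By (15),
$$\frac d{dt}\Big(\tfrac12s^{-2b}\|\eta y_\delta\|_2^2\Big)=s^{-2b}\int_\Omega\eta^2y_\delta\cdot\Big(\partial^\delta w+\frac bs(y_\delta-y)\Big).$$
The equation gives
$$\int_\Omega\eta^2y_\delta\cdot\partial^\delta w=-\int_\Omega(\partial^\delta S+\partial^\delta F):\nabla(\eta^2y_\delta).$$

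Integrate over $(t_1,t_*)$, apply (7), and let $\delta\to0$. By (8) and (14), $\partial^\delta S\to S_t$ in $L^2(L^{p'})$, while $y_\delta\to y$ in $L^2(W^{1,2})\subset L^2(L^p)$. Using (20), we obtain
$$\begin{aligned}\frac{\|\eta y(t_*)\|_2^2}{2(t_0-t_*)^{2b}}+\Big(\frac89-\frac{620}{729}\Big)J\le{}&\frac{\|\eta w\|^2_{L^\infty(L^2)}}{2(t_0-t_1)^{2b}}\\&+\int_{t_1}^{t_*}s^{-2b}\int_\Omega\big(2\eta|\nabla\eta||S_t||y|+|F_t||\nabla y|\big).\end{aligned}$$
The coefficient of $J$ is $28/729>0$. Now (8) and Young's inequality give (16). ∎

From now on $q=31/10$.

**Lemma 3.** *(i) Under (14), $\eta w\in L^\infty(t',t_2;L^q)$ for every $t'>t_1$.*

*(ii) In setting (L), suppose that (14) holds on $Q_4$, that $a(1)=1$, and that $|Du|\le1$ on $Q_4$. Then, with an absolute constant,*
$$\|w\|_{L^\infty(-4,0;L^q(B_2))}+\|V_t\|_{L^2(Q_2)}\le C.$$

*Proof.* (i) Let $t_0\ge t'$ be a Lebesgue point of $w$. Since $g\ge c>0$, Korn's inequality and (17) give
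$$\int_{t_1}^{t_*}s^{-2b}\big(\|\eta w\|^2_{W^{1,2}}+\|\eta y\|^2_{W^{1,2}}\big)\,dt\le C(1+J).$$
We have $|\nabla\eta|^2\le C\eta$, and $g^2\in L^\infty(L^3)$ because $3(p-2)\le p$. Hence
$$\int_\Omega g^2|\nabla\eta|^2|y|^2\le C\|g^2\|_3\|y\|_2\|\eta y\|_6.\tag{21}$$

Since $2b<1$, the right side of (16) is therefore at most $C(1+J)^{3/4}$. It follows, uniformly in $t_0$, that $\|\eta y\|_2\le Cs^b$ and that $\phi=s^{1/2-b}\|\eta y\|_{W^{1,2}}$ is bounded in $L^2(ds/s)$.

Put $\vartheta=\frac32-\frac3q=\frac{33}{62}$, so that $\vartheta<2b$. By (15) and interpolation,
$$\|\eta w(t_0)\|_q\le\int_0^{t_0-t_1}\|\eta y\|_q\frac{ds}s\le C\int_0^{t_0-t_1}s^{b-\vartheta/2}\phi^\vartheta\frac{ds}s\le C.$$

(ii) Here $|S|\le1$ and $g\le1$. Test the equation with the localized $w$, and then its time difference quotient with the localized $\partial^\delta u$. This bounds $w$ in $L^\infty(L^2)$ and $V_t$ in $L^2(L^2)$ on $Q_3$ by an absolute constant.

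Apply (16) on $Q_3$, with $t_0\in(-4,0)$ and $\eta=1$ on $B_2$. We get $\|y\|_{L^2(B_2)}\le Cs^b$. Moreover, (18) gives $|Dv|\le1/s$. Thus the functions $v_i=v(t_0-2^{-i})$, $i\ge0$, satisfy
$$\|v_{i+1}-v_i\|_{L^2(B_2)}\le C2^{-ib},\qquad\|v_i\|_{W^{1,100}(B_2)}\le C2^i,$$
by (15) and Korn's inequality. The Gagliardo–Nirenberg inequality gives
$$\|v_{i+1}-v_i\|_{L^q(B_2)}\le C2^{i(\vartheta'-b(1-\vartheta'))},\qquad\vartheta'=\frac{\frac12-\frac1q}{\frac56-\frac1{100}}<0.216<\frac b{1+b}.$$
The series converges, which bounds $\|w(t_0)\|_{L^q(B_2)}$ for a.e. $t_0$. ∎

### 6.2. A Liouville theorem

We first record the standard estimate for a spatial difference quotient $\partial^\delta$. Let $u$ solve (11), and let $z=\partial^\delta u-c$ with a constant vector $c$. Let $\chi$ cut off between $B_\rho$ and $B_{\rho'}$. Test with $\varphi=\chi z$, or with $\varphi=\chi z-\mathcal B(z\cdot\nabla\chi)$ in the solenoidal case. Put $R=\nabla\varphi-\chi\nabla z$. By (7),
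$$\int_{B_\rho}|\partial^\delta V|^2\le C\int_{B_{\rho'}}\big(|\partial^\delta S||R|+|\partial^\delta F||\nabla\varphi|\big),\qquad\|R\|_k\le\frac{C\|z\|_{L^k(B_{\rho'})}}{\rho'-\rho}\quad(2\le k\le3).\tag{22}$$

**Lemma 4.** *There is an absolute $\gamma_0>0$ with the following property. Let $0<\gamma\le\gamma_0$, and let $V$ have finite $C^\gamma$ seminorm on $\mathbb R^3$. If the pair $(S,E)$ given by (6) with some profile is balanced, then $V$ is constant.*

*Proof.* Constants in this proof do not depend on $\gamma\le1/400$. Suppose that $V$ is not constant. Translating, dilating and rescaling $V$ and the profile, we may assume
$$\operatorname{osc}(V;B_r(x))\le r^\gamma\ \text{ for all }x,r,\qquad\operatorname{osc}(V;B_1)\ge\tfrac12.$$
Summation over dyadic balls gives $|V(x)-V(0)|\le C_0\gamma^{-1}|x|^\gamma$ with $C_0\ge1$. Put $m=|V(0)|+\gamma^{-1}$. Multiplying $\mathfrak g$ by a constant keeps the pair balanced, so we may assume $\mathfrak g(m)=1$. Then
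$$g(x)\le C(1+|x|)^{\gamma/3}.\tag{23}$$

**Step 1. (Rough bounds.)** For $r\ge1$ and $x,x'\in B_r$ we have
$$|E(x)-E(x')|\le C|V(x)-V(x')|+C(r^\gamma/\gamma)^{1/3}|V(x)-V(x')|^{2/3}.\tag{24}$$
Indeed, if $m>4C_0r^\gamma/\gamma$, then $h\ge m/2$ on $B_r$ and (9) applies directly. Otherwise we use (9) with
$$\max(g,g')\ge\min\Big(1,\big(|V-V'|/2m\big)^{1/3}\Big).$$
Consequently
$$\operatorname{osc}(E;B_r)\le C\gamma^{-1/3}r^\gamma\qquad(r\ge1).\tag{25}$$

The derivation of (22) applies to our pair, with $F=0$. Take for $c$ the mean over $B_{3r}$ of the corresponding derivative of $u$. By (8), Korn's inequality and the absorption lemma, $V\in W^{1,2}_{loc}$ and
$$\int_{B_r}|\nabla V|^2\le Cr\,\sup_{B_{3r}}g^2\,\operatorname{osc}(E;B_{3r})^2\le C\gamma^{-2/3}r^{1+3\gamma}\qquad(r\ge1).\tag{26}$$

The maximal function $G(x)=\sup_{\rho\le1+|x|}(|\nabla V|)_{B_\rho(x)}$ satisfies the same bound. By Fubini's theorem, some $x_0\in B_1$ has
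$$\int_{B_1(x_0)}|x-x_0|^{-2}G^2\le C\gamma^{-2/3}.$$
We move the origin to $x_0$, which changes only the constants in (23)–(26). Poincaré's inequality and (24) now give
$$\operatorname{osc}(V;B_r)^2\le C\gamma^{-2/3}r,\qquad\operatorname{osc}(E;B_r)^2\le C\gamma^{-10/9}r^{2/3}\qquad(r\le1).\tag{27}$$

Take $\varepsilon=4\gamma$ in the Appendix, and put
$$J_k=\int_{\mathbb R^3}(1+|x|)^{k\gamma}|x|^{-1-2\varepsilon}|\nabla V|^2.$$
Summing the preceding bounds over dyadic annuli, we find
$$J_4\le C\gamma^{-5/3},\qquad[E]_\varepsilon^2\le C\sum_{i\in\mathbb Z}2^{-2\varepsilon i}\operatorname{osc}(E;B_{2^i})^2\le C\gamma^{-5/3}.\tag{28}$$
By (8), (23) and Hölder's inequality,
$$\|S\|_\varepsilon^2\le CJ_{2/3}\le CJ_0^{5/6}J_4^{1/6}.\tag{29}$$

**Step 2. (Regularization of $E$.)** In the degenerate case we do not know that $E\in W^{1,2}_{loc}$. Let $E^\delta(x)$ be the average of $O\,E(\lambda O^{-1}x)\,O^T$ against a smooth approximate identity of width $\delta$ on the group of all $(\lambda,O)\in\mathbb R_+\times SO(3)$. The pair $(S,E^\delta)$ is balanced, and $[E^\delta-E]_\varepsilon\to0$ as $\delta\to0$.

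The group acts transitively on $\mathbb R^3\setminus\{0\}$, and the averaging maps constant fields to constant fields. Differentiating the kernel therefore gives
$$|\nabla E^\delta(x)|\le\frac C{\delta|x|}\big(|E-E(x)|\big)_{B_{C\delta|x|}(x)}.$$
By (28), this implies $\|E^\delta\|_\varepsilon<\infty$. By (9) and the pointwise Poincaré inequality, it also implies $g|\nabla E^\delta|\le CG$. Hence $|\nabla S:\nabla E^\delta|\le CG^2$.

On the open set $\{V\ne0\}\setminus\{0\}$ we have $\nabla E^\delta\to\nabla E$ in $L^2_{loc}$. Elsewhere $\nabla S=0$ a.e. By dominated convergence, $\mathcal H(S,E^\delta)\to\mathcal H(S,E)$.

**Step 3. (Conclusion.)** The fields $S$ and $E^\delta$ grow at most like $|x|^{2\gamma}$. By (27), their mean oscillations on $B_r$ are $O(r^{1/3})$ as $r\to0$. So Proposition 2 applies to $(S,E^\delta)$. Combining it with Proposition 1, (28) and (29), we get
$$J_0\le C\,\mathcal H(S,E)\le C\gamma\,\|S\|_\varepsilon[E]_\varepsilon\le C\gamma^{1-\frac5{36}-\frac56}J_0^{5/12}=C\gamma^{1/36}J_0^{5/12}.$$
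On the other hand, $J_0\ge c\int_{B_2}|\nabla V|^2\ge c'>0$ by the normalization and Poincaré's inequality. For small $\gamma$ this is a contradiction. ∎

### 6.3. Proof of Theorem 3

**Step 1. (The estimate when $V\in C^\gamma_{loc}(B_2)$.)** Put $d(x)=\frac32-|x|$ and
$$L=\sup\big\{d(x)^{\frac32+\gamma}r^{-\gamma}\operatorname{osc}(V;B_r(x)):\ x\in B_{3/2},\ r\le d(x)/2\big\}<\infty.$$
By Campanato's theorem it suffices to bound $L$. Suppose that $L_n\to\infty$ along a sequence of tensors and solutions with the same $K_1,\alpha,N$.

Choose $x_n,r_n$ attaining half of $L_n$, and put $\lambda_n=\operatorname{osc}(V_n;B_{r_n}(x_n))$. Since $\lambda_n\le CNr_n^{-3/2}$, we have
$$r_n/d(x_n)\to0,\qquad\lambda_n\ge cL_nr_n^\gamma.$$
The fields $\tilde V_n(x)=V_n(x_n+r_nx)/\lambda_n$ satisfy $\operatorname{osc}(\tilde V_n;B_1)=1$. They have uniformly bounded $C^\gamma$ seminorms on balls exhausting $\mathbb R^3$. Put
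$$m_n=|\tilde V_n(0)|,\qquad c_n=\mathfrak g_n(\lambda_n(1+m_n)),\qquad\tilde{\mathfrak g}_n=\mathfrak g_n(\lambda_n\,\cdot)/c_n.$$

The fields $\tilde S_n,\tilde E_n$ given by (6) are the dilations of $S_n/(c_n\lambda_n)$ and $c_nE_n/\lambda_n$. Since $\mathfrak g_n(1)=1$, we have $c_n\lambda_n\ge\min(\lambda_n,\lambda_n^{4/3})\ge cL_nr_n^{4\gamma/3}$. Hence the rescaled right sides satisfy
$$[\tilde F_n]_{C^\alpha}\le\frac{Nr_n^\alpha}{c_n\lambda_n}\to0.$$

If $m_n$ is bounded along a subsequence, then $\tilde V_n$ and $\tilde{\mathfrak g}_n$ subconverge locally uniformly. The limit contradicts Lemma 4.

If $m_n\to\infty$, pass to a subsequence along which
$$\tilde V_n-\tilde V_n(0)\to W,\qquad\tilde V_n(0)/m_n\to P,\qquad m_n\tilde{\mathfrak g}_n'(m_n)/\tilde{\mathfrak g}_n(m_n)\to\kappa\in[0,\tfrac13].$$
The logarithmic derivatives of the profiles are uniformly Lipschitz in $\log h$. Therefore
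$$\tilde S_n-\tilde S_n(0)\to W+\kappa(P:W)P,\qquad\tilde E_n-\tilde E_n(0)\to W-\kappa(P:W)P.$$
These limits form a balanced pair and are related by a constant positive definite map. By (12), the algebraic equations for $\hat W(\xi)$ have only the zero solution when $\xi\ne0$. So $W$ is a polynomial, and it is constant because $\gamma<1$. This contradicts $\operatorname{osc}(W;B_1)=1$.

**Step 2. (Smooth periodic solutions.)** Let $\mathcal A_n$ be given by (10), and let $f_n$ be smooth with zero mean on a torus. For $\theta\in[0,1]$ consider
$$-\operatorname{div}\mathcal A_n(Du)+\nabla\pi=\theta f_n,$$
in the relevant case of (11), with $u$ of zero mean. By linear Schauder theory, a solution with Hölder continuous $Du$ is smooth.

The set of $\theta$ admitting such a solution contains $0$. It is open by the implicit function theorem, since the linearization is invertible by the Lax–Milgram lemma and Schauder estimates. It is closed by the energy estimate and Step 1. Hence a smooth solution exists for $\theta=1$.

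**Step 3. (Weak solutions.)** Fix a concentric ball $B\Subset B_2$ and a cutoff $\chi\in C_c^\infty(B_2)$ equal to $1$ near $\overline B$. Let $U=\chi u$. In the solenoidal case, subtract $\mathcal B(u\cdot\nabla\chi)$, taken on an annulus away from $\overline B$. Regard $U$ as a field on a large torus, and put
$$f_*=-\operatorname{div}\mathcal A(DU)+\nabla(\chi\pi)\in W^{-1,p'}.$$

Let $f_n$ be mollifications of $f_*$, and let $u_n$ be the solutions from Step 2. By monotonicity,
$$\|Du_n-DU\|_p^{p-1}\le C\big(\|f_n-f_*\|_{W^{-1,p'}}+\|(\mathcal A_n-\mathcal A)(DU)\|_{p'}\big)\to0.$$
On $B$, $f_n$ is the divergence of a mollification of $F$. Step 1 thus bounds $V_n$ in $C^\gamma_{loc}(B)$, uniformly in $n$. Hence $V\in C^\gamma_{loc}(B_2)$, and Step 1 applies to $u$ itself. ∎

### 6.4. Proof of Theorem 1

**Step 1. (Continuity of $Du$ for $\mu>0$.)** We first check that (14) holds locally. For $p<3$ this is [6, Theorem 1 (ii), (iii)] with $d=3$.

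For $p=3$, part (i) of the same theorem gives locally, for every $\theta<1$,
$$u\in N^{2\theta/3,3}(W^{1,3})\cap N^{1+\theta,3/2}(W^{-1,3/2}).$$
Hence $u\in L^\infty(W^{1,3})$, and (3), applied after a cutoff, gives $w\in L^2(L^2)$. In the localized energy estimate for the time difference quotient $\partial^\delta u$, the spatial cutoff term is bounded as in (21) by $C\|\partial^\delta u\|_2\|\eta\,\partial^\delta u\|_6$. Since $\mu>0$, the inequalities of Korn, Sobolev and Young allow us to absorb the second factor. This proves (14).

By Lemma 3(i), $w\in L^\infty(L^q)$ locally. On a.e. time level we can therefore write $-w=\operatorname{div}F$ on a ball, with $F$ uniformly bounded in $W^{1,q}\subset C^{1/31}$. Theorem 3 gives $V\in L^\infty(C^\gamma)$ locally, with an absolute $\gamma$. Since $V_t\in L^2(L^2)$, interpolation shows that $V$ is Hölder continuous in space-time. By (9),
$$|E-E'|\le C\big(|V-V'|+|V-V'|^{2/3}\big),$$
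with $C$ depending only on $a(1)$. So $Du$ is Hölder continuous as well.

**Step 2. (Estimates independent of $\mu>0$.)** Repeat the last paragraph with Lemma 3(ii) in place of Lemma 3(i). For an absolute $\gamma_1>0$ this gives
$$a(1)=1\ \text{ and }\ |Du|\le1\text{ on }Q_4\Subset\Omega_I\quad\Longrightarrow\quad\|Du\|_{C^{\gamma_1}(Q_1)}\le C(K_1).\tag{30}$$

To prove (13), scale to $R=1$. Let $d(x,t)=1-\max(|x|,|t|^{1/2})$, and let $z_0=(x_0,t_0)$ maximize $d^{5/2}|Du|$ over $\overline{Q_1}$. Put $d_0=d(z_0)$ and $M=|Du(z_0)|$. We may assume $d_0^{5/2}M\ge1$. On $Q_{d_0/2}(z_0)$ we have $|Du|\le\lambda:=6M$.

Since $a(\lambda)\ge1/K_2$, for $r=c(K_2)d_0$ the function
$$\tilde u(x,t)=\frac1{\lambda r}\,u\Big(x_0+rx,\ t_0+\frac{r^2t}{a(\lambda)}\Big)$$
satisfies the hypotheses of (30), with viscosity $a(\lambda\,\cdot)/a(\lambda)$. Hence $|D\tilde u|\ge1/12$ on a cylinder $Q_{c'}$ with $c'=c'(K_1)$. It follows that
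$$\int_{Q_1}|Du|^p\ge c\,\frac{M^pd_0^5}{a(\lambda)}\ge c\,M^2d_0^5.$$
This proves (13). Now (30), rescaled, bounds local Hölder norms of $Du$ in terms of $\|Du\|_{L^p}$, independently of $\mu$.

**Step 3. (The degenerate case and the full gradient.)** Let $\mu=0$ and fix a cylinder $Q\Subset\Omega_I$. Monotone operator theory gives a solution $u_n$ of (1) in $Q$, with $\mathcal A_n$ from (10), that agrees with $u$ on the parabolic boundary. Testing with $u_n-u$, we get
$$\int_Q|Du_n-Du|^p\le C\int_Q|(\mathcal A_n-\mathcal A)(Du)|^{p'}\to0.$$
So the estimates of Step 2 pass to the limit.

Finally, for any $\mu$, the identity $\Delta u=2\operatorname{div}E-\nabla\operatorname{tr}E$ and Schauder estimates give $u\in L^\infty(C^{1,\gamma_1})$ locally. Since $u_t=\operatorname{div}S$ with $S$ bounded, interpolation shows that $\nabla u$ is Hölder continuous in space-time. ∎

### 6.5. Proofs of Theorem 2 and Corollary 1

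All time regularity below is local in $(0,\infty)$. Let $X$ be the space of solenoidal $W^{1,p}$ fields with the given boundary conditions.

**Step 1. (Verification of (14).)** We start from
$$u\in N^{1/2,2}(L^2),\qquad u\in L^k(X)\ \text{ for all }k<\infty.$$
For no-slip walls this follows from [4, Corollary 3.2], which gives $u\in N^{1/2,\infty}(L^2)\cap N^{1/p,p}(X)$. On the torus, data in $X$ produce a solution with $u\in L^\infty(X)$ and $u_t\in L^2(L^2)$, see [13, Chapter 5]. By weak–strong uniqueness, our solution agrees with such a solution from a.e. positive time on.

Let $\Delta_\delta$ be the time difference. The convective term in its energy estimate is bounded by $\|\nabla u\|_2\|\Delta_\delta u\|_4^2$. Since $\mu>0$, we obtain
$$\frac d{dt}\|\Delta_\delta u\|_2^2+\|\Delta_\delta V\|_2^2\le C\big(1+\|\nabla u\|_2^4\big)\|\Delta_\delta u\|_2^2+C\delta^2.\tag{31}$$

Suppose that $u\in N^{\theta,2}(L^2)$ with $\theta<1$. Gronwall's lemma with a time cutoff gives $V\in N^{\theta,2}(L^2)$. Then (9) gives $u\in N^{2\theta/p,p}(X)\cap N^{\theta,2}(W^{1,2})$. By (8) and Hölder's inequality, $S$ and $u\otimes u$ belong to $N^{\theta,p'}(L^{p'})$. Hence $u\in N^{1+\theta,p'}(X^*)$. By (3) and $p\le3$,
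$$u\in N^{\frac12+\frac56\theta,\,2}(L^2).$$

Two such steps from $\theta=\frac12$ give $w\in L^2(L^2)$. A last application of (31) gives the first line of (14).

Write $f=\operatorname{div}F_0$ with $F_0$ smooth, and put $F=F_0-u\otimes u$. Then $\|F_t\|_2\le C(1+\|u\|_6\|w\|_3)$, which gives the second line. By Lemma 3(i), $w\in L^\infty(L^q(\Omega))$.

**Step 2. (Time levels.)** On a.e. time level, $u$ solves (11) in interior balls with right side $\operatorname{div}(F_1-u\otimes u)$, where $F_1$ is uniformly bounded in $W^{1,q}$. Use (22) with $c=0$, and put $I(\rho)=1+\int_{B_\rho}|\partial^\delta V|^2$. On $B_{\rho'}$ we have
$$\|\partial^\delta S\|_{p'}+\|\nabla z\|_2\le CI(\rho')^{1/2},\qquad\|\partial^\delta(u\otimes u)\|_2\le C\|z\|_3\le CI(\rho')^{1/4}.$$
Therefore $I(\rho)\le C(\rho'-\rho)^{-1}I(\rho')^{3/4}$. Young's inequality and the absorption lemma bound $u$ in $W^{2,2}_{loc}\subset C^{1/2}_{loc}$.

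Thus $F_1-u\otimes u$ is uniformly Hölder continuous, and Theorem 3 gives $u\in L^\infty(C^{1,\gamma}_{loc})$. Interpolation with $w\in L^\infty(L^2)$ shows that $\nabla u$ is Hölder continuous in space-time.

**Step 3. (Higher regularity on the torus.)** Suppose that $\mathcal A'$ is locally Hölder continuous. Spatial difference quotients of $u$ then solve linear generalized Stokes systems with positive definite, uniformly Hölder continuous coefficients. Their right sides are divergences of uniformly Hölder continuous fields. Linear Schauder theory (see [18]) bounds their gradients in $L^\infty(C^{\gamma'})$ for some $\gamma'>0$. Interpolation and the equation give Hölder continuity of $\nabla^2u$, $u_t$ and $\nabla\pi$. For smooth $\mathcal A$ this argument iterates.

Let $\mathcal A$ and $u(0)$ be smooth, and replace $f$ by its solenoidal part. The equation determines a formal Taylor series in $t$ at $t=0$. By Borel's lemma, choose a smooth solenoidal field of zero mean on $\mathbb T^3\times[-1,0]$ with this series, and use it to extend $u$. The extension is a weak solution on $(-1,\infty)$ with a smooth force. Hence it is smooth near $t=0$. This proves Theorem 2.

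Corollary 1 follows from Theorems 1 and 2, since $Q\mapsto|Q|Q$ has a Lipschitz derivative. ∎

## 7. Appendix

We construct a bilinear form $\mathcal H$ that almost vanishes on balanced pairs and is coercive on pairs obeying (6). Fix $0<\varepsilon\le1/100$.

### 7.1. Definition of the form

Write $x=e^\tau\theta$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mathbb S^2)$ with normalized measure, and let $\bar W(\tau)$ be the spherical mean. Put
$$\|W\|_\varepsilon^2=\frac1{4\pi}\int_{\mathbb R^3}|x|^{-1-2\varepsilon}|\nabla W|^2,\qquad[W]_\varepsilon^2=\int_{\mathbb R}e^{-2\varepsilon\tau}\big\|W(e^\tau\cdot)-(W)_{B_{e^\tau}}\big\|^2d\tau.$$

Rotations act on symmetric tensor fields by $W\mapsto O\,W(O^{-1}\cdot)\,O^T$. Multiples of the identity have spin $\varsigma=0$, and traceless tensors have spin $\varsigma=2$. By the Clebsch–Gordan rule, fields on $\mathbb S^2$ split orthogonally into modes $W_m$, where $m=(l,j,\varsigma)$ and $|l-\varsigma|\le j\le l+\varsigma$. The entries of $W_m$ are spherical harmonics of degree $l$, and $W_m$ lies in an irreducible representation of dimension $2j+1$.

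With $L_{ik}=x_i\partial_k-x_k\partial_i$, define
$$(\mathcal CW)_{in}=\sum_k(L_{ik}W_{kn}+L_{nk}W_{ik}).$$
Expanding the Casimir operator of the rotation action gives $-\Delta_{\mathbb S^2}+\varsigma(\varsigma+1)-2\mathcal C$. Since its eigenvalue is $j(j+1)$, the operator $\mathcal C$ acts on the mode $m$ by
$$c_m=\tfrac12\big(l(l+1)+\varsigma(\varsigma+1)-j(j+1)\big).$$

Put $A_m=l(l+1)+c_m+\frac34$ for $l\ge1$, and $A_m=0$ for $l=0$. For $t\ge0$ let
$$H_m(t)=t+A_m-\frac{\alpha_mt+\beta_mk_m^2}{t+k_m^2}.$$
For $\varsigma=2$ the parameters are given in the table, where $N_j=t+j^2+j-3$. The last column follows by substitution.

| $(l,j)$ | $A_m$ | $\alpha_m$ | $\beta_m$ | $k_m$ | $H_m(t)$ |
|---|---|---|---|---|---|
| $(j-1,j)$, $j\ge2$ | $(j-1)^2+\frac{11}4$ | $\frac{11}4$ | $\frac{11}4$ | $4$ | $t+(j-1)^2$ |
| $(j+1,j)$, $j\ge1$ | $(j+2)^2+\frac{11}4$ | $\frac{11}4$ | $\frac{11}4$ | $4$ | $t+(j+2)^2$ |
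| $(2,0)$ | $\frac{51}4$ | $\frac{15}4$ | $\frac{15}4$ | $4$ | $t+9$ |
| $(1,1)$ | $\frac{23}4$ | $3$ | $\frac{297}{64}$ | $4$ | $\frac{(t+1)(t+71/4)}{t+16}$ |
| $(3,1)$ | $\frac{83}4$ | $3$ | $3$ | $4$ | $t+\frac{71}4$ |
| $(0,2)$ | $0$ | $5$ | $0$ | $3$ | $\frac{t(t+4)}{t+9}$ |
| $(2,2)$ | $\frac{39}4$ | $\frac{23}4$ | $\frac{23}4$ | $4$ | $t+4$ |
| $(4,2)$ | $\frac{123}4$ | $\frac{23}4$ | $\frac{23}4$ | $4$ | $t+25$ |
| $(j-2,j)$, $j\ge3$ | $(j-2)(j-3)+\frac34$ | $\frac{27}4$ | $\frac34\big(\frac{j-5}{j+1}\big)^2$ | $j+1$ | $N_j\frac{t+(j-2)^2}{t+(j+1)^2}$ |
| $(j,j)$, $j\ge3$ | $j^2+j+\frac{15}4$ | $\frac{27}4$ | $\frac{27}4$ | $4$ | $N_j$ |
| $(j+2,j)$, $j\ge3$ | $(j+3)(j+4)+\frac34$ | $\frac{27}4$ | $\frac34\big(\frac{j+6}j\big)^2$ | $j$ | $N_j\frac{t+(j+3)^2}{t+j^2}$ |

For $\varsigma=0$ and $l=j\ge1$, take the row $(j,j)$ and lower each of $A_m,\alpha_m,\beta_m$ by $3$. This leaves $H_m$ unchanged. For $\varsigma=l=j=0$, take $\alpha_m=\beta_m=0$ and $k_m=4$, so that $H_m=t$.

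Thus $0\le\alpha_m,\beta_m\le\frac{27}4$ and $k_m\ge3$. The function $H_m=H_{l,j}$ does not depend on $\varsigma$. The table is chosen so that, whenever both modes exist,
$$\frac{H_{l+2,j}(t)}{H_{l,j}(t)}=\frac{t+(l+3)^2}{t+l^2}.\tag{32}$$

Define
$$R_mW(\tau)=k_m\int_{-\infty}^\tau e^{-k_m(\tau-\tau')}W_m(\tau')\,d\tau',\qquad T_mW=W_m-R_mW,$$
$$\mathcal N(S,E)=\sum_m\int e^{-2\varepsilon\tau}\big(\alpha_m\langle T_mS,T_mE\rangle+\beta_m\langle R_mS,R_mE\rangle\big)\,d\tau.$$
Our form is
$$\begin{aligned}\mathcal H(S,E)={}&\frac1{4\pi}\int|x|^{-1-2\varepsilon}\,\nabla S:\nabla E\,dx\\&+\int e^{-2\varepsilon\tau}\Big(\langle\mathcal CS,E\rangle+\tfrac34\langle S-\bar S,E-\bar E\rangle\Big)d\tau-\mathcal N(S,E).\end{aligned}$$
It is unchanged when constants are added to $S$ or $E$. All its terms except the first are bounded by $C\|S\|_\varepsilon[E]_\varepsilon$.

For $z=\varepsilon+i\omega$ put $W^\sharp(z,\theta)=\int e^{-z\tau}\big(W(e^\tau\theta)-W(0)\big)d\tau$. For continuous fields with finite $\|\cdot\|_\varepsilon$, Hardy's inequality and Plancherel's theorem give
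$$\mathcal H(S,E)=\frac1{2\pi}\sum_m\int\tilde H_m(z)\langle S^\sharp_m,E^\sharp_m\rangle\,d\omega,\qquad\tilde H_m(z)=|z|^2+A_m-\frac{\alpha_m|z|^2+\beta_mk_m^2}{|z+k_m|^2}.\tag{33}$$
In the same sense, $\|\cdot\|_\varepsilon^2$ has symbol $|z|^2+l(l+1)$. The symbol of $[\cdot]_\varepsilon^2$ is $1$ for $l\ge1$ and $|z|^2/|z+3|^2$ for $l=0$.

### 7.2. Results on the form

**Proposition 1 (Coercivity).** *Let $V\in W^{1,2}_{loc}(\mathbb R^3)$ be continuous, with $V=O(|x|^{\varepsilon/2})$ at infinity. Let $S,E$ be given by (6) with any profile. If $\|V\|_\varepsilon$, $\|S\|_\varepsilon$ and $[E]_\varepsilon$ are finite, then*
$$\mathcal H(S,E)\ge\tfrac1{500}\|V\|_\varepsilon^2.$$

**Proposition 2 (Almost orthogonality).** *Let $(S,E)$ be a balanced pair of continuous fields with $\|S\|_\varepsilon,\|E\|_\varepsilon<\infty$. Assume that, for $W=S$ and $W=E$,*
$$\int_0^\infty\big(|W-W(0)|\big)_{B_r}\,r^{-1-\varepsilon}\,dr<\infty.$$
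*Then $|\mathcal H(S,E)|\le C\varepsilon\|S\|_\varepsilon[E]_\varepsilon$ with an absolute $C$.*

### 7.3. Proofs

**Proof of Proposition 1.** We may assume $V\not\equiv0$.

**Step 1. (The terms other than $\mathcal N$.)** By (7), $\nabla S:\nabla E\ge\frac89|\nabla V|^2$. Since $L_{ik}g$ is antisymmetric in $i,k$ and $V^2$ is symmetric, we have $\mathcal CS:E=\mathcal CV:V$ pointwise. Averaging (7) over pairs of points of a sphere gives
$$\langle S-\bar S,E-\bar E\rangle\ge\|V-\bar V\|^2-\tfrac19\|h-\bar h\|^2\ge\|V-\bar V\|^2-\tfrac1{18}\|\nabla_\theta h\|^2.$$
Hence
$$(\mathcal H+\mathcal N)(S,E)\ge(\mathcal H+\mathcal N)(V,V)-\big(\tfrac19+\tfrac1{24}\big)\|V\|_\varepsilon^2.\tag{34}$$

**Step 2. (Localization in scale.)** The size of the viscosity may change from one scale to another, so we localize $\mathcal N$. For $\sigma\in\mathbb R$ and $k\ge3$, let
$$\rho(\tau)=\tfrac2\pi\operatorname{sech}^3(\tau-\sigma),\qquad\rho_k=\frac{k\rho-\rho'}{k+2\varepsilon}\ge0.$$
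Let $d\nu=c\,e^{-2\varepsilon\sigma}d\sigma$, with $c$ chosen so that $\int\rho\,d\nu=e^{-2\varepsilon\tau}$. Differentiating in $\tau$ and using $\operatorname{sech}''=\operatorname{sech}-2\operatorname{sech}^3$, we find
$$\int\rho_k\,d\nu=e^{-2\varepsilon\tau},\qquad\int\tfrac2\pi\operatorname{sech}(\tau-\sigma)\,d\nu=\frac{2e^{-2\varepsilon\tau}}{1-4\varepsilon^2}.\tag{35}$$
Thus $\mathcal N=\int\mathcal N_\sigma\,d\nu$, with the non-negative symmetric forms
$$\mathcal N_\sigma(S,E)=\sum_m\int\big(\alpha_m\rho\,\langle T_mS,T_mE\rangle+\beta_m\rho_{k_m}\langle R_mS,R_mE\rangle\big)\,d\tau.$$

For a field $Z$ we have $T_mZ=k_m^{-1}\partial_\tau R_mZ$. Expanding the square of $Z_m=T_mZ+R_mZ$ and integrating by parts gives
$$\sum_m\int\big(\rho\|T_mZ\|^2+\rho_{k_m}\|R_mZ\|^2\big)\,d\tau\le\int\rho\|Z\|^2\,d\tau.\tag{36}$$

For fixed $\sigma$, put
$$\lambda=\Big(\int\rho\,\|h^2\|^2d\tau\Big)^{1/4},\qquad Z=\frac12\Big(\frac S{\mathfrak g(\lambda)}+\mathfrak g(\lambda)E\Big)-V.$$
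Since $\mathcal N_\sigma$ is non-negative, polarization gives $\mathcal N_\sigma(S,E)\le\mathcal N_\sigma(V+Z,V+Z)$.

For $0\le x<45$ write $\hat x=45x/(45-x)$. Then $x\|P+Q\|^2\le\hat x\|P\|^2+45\|Q\|^2$. Let $\hat{\mathcal N}_\sigma$ and $\hat{\mathcal N}$ be the forms with coefficients $\hat\alpha_m,\hat\beta_m$. By (36),
$$\mathcal N_\sigma(S,E)\le\hat{\mathcal N}_\sigma(V,V)+45\int\rho\|Z\|^2d\tau.\tag{37}$$

**Step 3. (The size of $Z$.)** With $x=\frac13|\log(h/\lambda)|$, the definition of a profile gives $|Z|\le h(\cosh x-1)$. We claim that
$$240(\cosh x-1)^2\le\sinh^23x.$$
For $e=\cosh x-1>0$ this reads $240e\le(2+e)(3+8e+4e^2)^2$. Since $216e(e-\frac14)^2\ge0$, the right side minus the left side is at least
$$18-135e+224e^2+216e^3\ge18-\tfrac{297}2e+332e^2.$$
The last polynomial has negative discriminant, which proves the claim.

As $h\sinh3x=|h^2-\lambda^2|/(2\lambda)$, we obtain
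$$\int\rho\|Z\|^2d\tau\le\frac1{960\lambda^2}\int\rho\|h^2-\lambda^2\|^2d\tau=\frac1{480}\Big(\lambda^2-\int\rho\|h\|^2d\tau\Big).$$

The metric $\operatorname{sech}^2(\tau-\sigma)(d\tau^2+d\theta^2)$ is that of the unit sphere $\mathbb S^3$ with two points removed. Its normalized volume is $\rho\,d\tau$ times the normalized measure on $\mathbb S^2$. The inequality of Beckner [1] and Bidaut-Véron & Véron [2] states that, for the normalized measure,
$$\|h\|^2_{L^4(\mathbb S^3)}-\|h\|^2_{L^2(\mathbb S^3)}\le\tfrac23\|\nabla h\|^2_{L^2(\mathbb S^3)}.$$
Therefore
$$\int\rho\|Z\|^2d\tau\le\frac1{720}\int\tfrac2\pi\operatorname{sech}(\tau-\sigma)\big(\|\partial_\tau h\|^2+\|\nabla_\theta h\|^2\big)d\tau.$$
Integrating (37) against $\nu$ and using (35), we get
$$\mathcal N(S,E)\le\hat{\mathcal N}(V,V)+\frac{\|V\|_\varepsilon^2}{8(1-4\varepsilon^2)}.\tag{38}$$

**Step 4. (The remaining quadratic form.)** We show that
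$$(\mathcal H+\mathcal N-\hat{\mathcal N})(V,V)\ge\tfrac7{25}\|V\|_\varepsilon^2.\tag{39}$$
Since $|z+k|^2\ge|z|^2+k^2$, the symbol of the left side is at least
$$\Big(1-\frac{(\hat\alpha_m-\hat\beta_m)_+}{k_m^2}\Big)|z|^2+H_m(0)-\frac{\beta_m^2}{45-\beta_m}.$$

The coefficient of $|z|^2$ is at least $\frac38$. For $k_m\ge4$ this follows from $\hat\alpha_m<8$. The value $k_m=3$ occurs only for $(l,j)=(0,2)$, where $\hat\alpha_m=\frac{45}8$, and for $(5,3)$, where $\alpha_m=\beta_m$.

It remains to check that $H_m(0)-\beta_m^2/(45-\beta_m)\ge\frac7{25}l(l+1)$. It suffices to do so for $\varsigma=2$.

- For $l=0$ both sides vanish.
- For $l=1$ and $j=1,2,3$, the left side equals respectively
$$\tfrac{71}{64}-\tfrac{88209}{165312}>0.57,\qquad1-\tfrac{121}{676}>0.82,\qquad\tfrac9{16}-\tfrac9{11472}>0.561.$$
The right side is $0.56$.
- For $l=j-2\ge2$ we have $\beta_m\le\frac34$. The left side is at least $l(l-1)-\frac1{50}$, which suffices.
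- In all other cases $l\ge2$ and $H_m(0)\ge l^2$. The left side is at least $l^2-\frac65$, which suffices.

This proves (39). Finally,
$$\tfrac7{25}-\tfrac19-\tfrac1{24}-\tfrac18=\tfrac1{450}.$$
So (34), (38) and (39) give the assertion for $\varepsilon\le1/100$. ∎

**Proof of Proposition 2.** Fix $z=\varepsilon+i\omega$. For $W=S$ and $W=E$, the integral
$$|x|^zW^\sharp(z,\theta)=\int_0^\infty\big(W(\lambda x)-W(0)\big)\lambda^{-z-1}d\lambda$$
converges in $L^1_{loc}(\mathbb R^3)$. So these two homogeneous fields form a balanced pair.

Call the set of modes with a given $j$ and a given parity of $l$ a *block*. The projection onto a block is a weighted average over $O(3)$, so it preserves balanced pairs.

For a spherical harmonic $Y_l$, the Fourier transform of $|x|^zY_l$ away from the origin is
$$c(z)\,i^{-l}\,\Gamma_l(z)\,|\xi|^{-3-z}Y_l,\qquad\Gamma_l(z)=\frac{\Gamma\big(\frac{l+3+z}2\big)}{\Gamma\big(\frac{l-z}2\big)},\qquad c(z)\ne0.$$
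This is [19, Chapter IV, Theorem 4.1] for $-3<\operatorname{Re}z<0$, and it extends by analytic continuation. Integrating (12) over the unit sphere, we obtain for every block
$$\sum_{m\in\text{block}}|\Gamma_l(z)|^2\langle S_m^\sharp,E_m^\sharp\rangle=0.\tag{40}$$

Let $l_0$ be the smallest $l$ in the block, and put $H_m^*(z)=H_{l_0,j}(|z|^2)\,|\Gamma_l(z)/\Gamma_{l_0}(z)|^2$. By (40), we may replace $\tilde H_m$ in (33) by $\tilde H_m-H_m^*$. Now
$$\Big|\frac{\Gamma_{l+2}(z)}{\Gamma_l(z)}\Big|^2=\frac{|l+3+z|^2}{|l-z|^2}=\frac{|z|^2+(l+3)^2}{|z|^2+l^2}\Big(1+O\Big(\frac\varepsilon{1+l+|z|}\Big)\Big).$$
A block contains at most three values of $l$. Hence (32) gives $|H_m^*(z)-H_m(|z|^2)|\le C\varepsilon(l+|z|)$, and this difference vanishes for $l=0$.

Directly from (33), $|\tilde H_m(z)-H_m(|z|^2)|$ is at most $C\varepsilon$ for $l\ge1$, and at most $C\varepsilon|z|^2/|z+3|$ for $l=0$. Thus $|\tilde H_m-H_m^*|$ is bounded by $C\varepsilon$ times the geometric mean of the symbols of $\|\cdot\|_\varepsilon^2$ and $[\cdot]_\varepsilon^2$. The Cauchy–Schwarz inequality completes the proof. ∎
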